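\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,times}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F_2}
\newcommand{\RP}{\R P}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\ret}{\mathrm{ret}}
\newcommand{\inv}{^{-1}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\lieg}{\mathfrak g}
\newcommand{\liel}{\mathfrak l}
\newcommand{\ba}{\mathbf a}
\newcommand{\td}{\tilde\delta}
\newcommand{\calS}{\mathcal S}
\newcommand{\calW}{\mathcal W}
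\newcommand{\calD}{\mathcal D}
\newcommand{\calO}{\mathcal O}
\newcommand{\calK}{\mathcal K}

\title[Measurable factors of algebraic actions]{Measurable factors of algebraic actions of higher-rank lattices on topological manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a lattice in a simple linear Lie group $G$ act by homeomorphisms on a topological $d$-manifold, and suppose that $G$ has real rank at least $4d+10$. We show that an ergodic invariant probability measure which is a measurable factor of an algebraic action is carried by a finite orbit. The same conclusion holds for factors of Bernoulli shifts, of ergodic measure-preserving $G$-actions, and of finite extensions of the action on $G/Q$ for a maximal parabolic subgroup $Q$. We use no regularity of the action and no torsion in the lattice. The proofs rest on a Borsuk--Ulam theorem for equivariant measurable sections of the suspension.
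\end{abstract}
\maketitle

\section{Introduction and statement of results}

This paper concerns actions of higher-rank lattices $\Gamma\subset G$ by \emph{homeomorphisms} of manifolds. For smooth actions in low dimensions much is now known. Brown, Rodriguez Hertz, and Wang \cite{BRHW} produced an invariant measure below a critical dimension. At that dimension they showed that, in the absence of an invariant measure, the action contains a measurable copy of a finite extension of a projective action. Their method is one of the ingredients in the work on Zimmer's conjecture in \cite{BFH,ABZ}; see \cite{BDZ} for $C^1$ actions and \cite{LM} for the volume-preserving conjecture. All of these arguments start from the derivative cocycle.

One expects that actions by homeomorphisms in low dimensions also have finite image. A basic difficulty is that, without derivatives, the ergodic theory of an action need not see the dimension of the manifold. For example, every ergodic automorphism of a torus of any dimension is measurably isomorphic to an area-preserving homeomorphism of the $2$-torus \cite{LT}. It is therefore conceivable that the \emph{standard} actions of $\Gamma$, on tori, on homogeneous spaces, or on projective spaces, reappear up to measurable isomorphism on a manifold of small dimension.

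We show that this does not happen when the dimension is less than about a quarter of the real rank. Theorem \ref{thm:alg} treats all measure-preserving algebraic actions. Theorem \ref{thm:prod} treats Bernoulli shifts and restrictions of measure-preserving $G$-actions. Theorem \ref{thm:proj} treats finite extensions of projective actions.

The common idea is the following. After inducing to $G$, a measurable equivariant map from one of these actions to the manifold $M$ becomes a measurable section of a bundle with fiber $M$. If we require equivariance only under a product $H$ of copies of $\SL(2,\R)$, this section moves in a large family, which is continuous in measure. We prove that such families obey the Borsuk--Ulam theorem, just as families of points of $M$ do (Proposition \ref{prop:BU}). Continuity in measure permits jumps on small sets, and the spectral gap of the factors of $H$ shows that these jumps are cohomologically negligible.

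Playing a deformation against the spectral gap of commuting groups is an idea of Popa \cite{Pop}, who used it for $1$-cocycles. The use of cohomological expansion to constrain arbitrary continuous maps goes back to Gromov \cite{Gro}; see \cite{BS} for related results and questions on lattices. Our expansion lemma is a measurable version of the local minimality argument of \cite{KKL,EK}, in the cubical form of \cite{DLV}.

\subsection{Introduction}
Throughout, $G$ is a connected linear Lie group with simple Lie algebra $\lieg$ and real rank $r$, and $\Gamma\subset G$ is a lattice, uniform or not. We let $M$ be a second countable topological manifold of dimension $d\ge1$ without boundary. It need not be compact or connected. We fix an action $\alpha\colon\Gamma\to\Homeo(M)$. A boundary can be accommodated by attaching an open collar.

For the circle, finiteness of $\alpha(\Gamma)$ in higher rank results from \cite{Wit,Ghy,BM,DH}. In higher dimensions there are strong restrictions coming from finite subgroups of $\Gamma$ (see for instance \cite{BV}), but these disappear on passing to a torsion-free subgroup of finite index. Continuous factors of projective actions which are themselves smooth actions are classified in \cite{BRHW2}. Here the factor map is only measurable and the target action is only continuous.

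We do not prove the topological version of Zimmer's conjecture, nor the existence of an invariant measure for every low-dimensional action by homeomorphisms. Our results leave open invariant measures of unknown type, projective factors with small Levi subgroup (such as the full flag manifold), and actions whose only ergodic stationary measures lie on finite orbits.

\subsection{Facts from the structure of Lie groups}\label{sec:facts}
In our range of ranks the restricted root system of $\lieg$ is of classical type. We identify the simple roots with $\{1,\dots,r\}$ in the usual way, so that $1,\dots,r-1$ is a chain of type $A$ in the Dynkin diagram. For a connected set $J$ of simple roots, the root spaces of $\pm J$ generate a simple Lie algebra; let $G_J\subset G$ be the corresponding connected subgroup. If $I$ and $J$ are disjoint and not adjacent, then $G_I$ and $G_J$ commute. If $I\subset\{1,\dots,r-1\}$ is an interval with $m$ elements, there is a homomorphism $\SL(m+1,\R)\to G_I$ with finite kernel.

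Besides the Howe--Moore theorem, we use the following known results.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} A proper subalgebra of $\mathfrak{sl}(d+2,\R)$ has codimension at least $d+1$ (see \cite{Stu}). The same then holds in any simple Lie algebra containing $\mathfrak{sl}(d+2,\R)$, as the conjugates of this subalgebra span it.
\item\label{F2} (Superrigidity \cite{Mar,FM}.) Let $r\ge2$. After passing to a finite linear cover of $G$ and a finite-index subgroup of the lattice, a homomorphism from $\Gamma$ to a real algebraic group takes the form $\gamma\mapsto\rho(\gamma)\kappa(\gamma)$. Here $\rho$ is a continuous homomorphism from $G$ to that group, and $\kappa$ is a homomorphism whose image has compact connected closure commuting with $\rho(G)$.
\item\label{F3} (See \cite[\S2.3]{BFH}.) Let $r\ge2$. If $\Gamma$ maps with dense image to a compact connected Lie group, then that group is semisimple and each of its simple factors is a compact form of a simple factor of $\lieg\otimes\mathbb C$. In particular each factor has rank at least $r$.
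\item\label{F4} (Cowling \cite{Cow}.) Let $G_0$ be a connected simple Lie group with finite center and real rank at least $2$. There is $m$ such that, for every unitary representation $U$ of $G_0$ without nonzero invariant vectors, $U^{\otimes m}$ is contained in a multiple of the regular representation.
\item\label{F5} (Ratner \cite{Rat}.) On the quotient of a Lie group by a lattice, an ergodic invariant probability measure of a connected subgroup generated by unipotent one-parameter subgroups is the invariant measure on a closed orbit of a connected group containing that subgroup.
\end{enumerate}

\subsection{Statement of results}
Measure spaces are standard, and equivariance of measurable maps is understood almost everywhere.

\subsubsection{Measure-preserving algebraic actions}
\begin{definition}
Let $L$ be a Lie group, $\Lambda\subset L$ a lattice, and $K\subset L$ a compact subgroup such that $Y=K\backslash L/\Lambda$ is connected. Equip $Y$ with the image of the Haar probability measure. An action of $\Gamma$ on $Y$ is \emph{algebraic} if each element acts by a map
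\[
Kl\Lambda\mapsto K\theta(l)b\Lambda,
\]
where $\theta\in\Aut(L)$ and $b\in L$ satisfy $\theta(K)=K$ and $b\inv\theta(\Lambda)b=\Lambda$.
\end{definition}
This includes affine actions on tori and nilmanifolds, actions by translations on $L/\Lambda$, and isometric actions on homogeneous spaces of compact groups.

\begin{theorem}\label{thm:alg}
Suppose $r\ge4d+10$. Let $\Gamma$ act algebraically on $Y$ and let $\phi\colon Y\to M$ be measurable and equivariant. Then $\phi(y)$ has finite $\Gamma$-orbit for almost every $y$.
\end{theorem}

The action of $\SL(n,\Z)$ on the $n$-torus shows that a bound linear in $d$ is necessary. We do not expect the constant $4$ to be optimal.

In the preprint \cite{RHW}, Rodriguez Hertz and Wang prove that a real-analytic action of $\Gamma$ on a closed manifold, preserving an ergodic smooth volume, is measurably isomorphic to the action induced from an algebraic action of a finite-index subgroup. Theorem \ref{thm:alg}, applied to that subgroup, gives the following. Nothing else below depends on \cite{RHW}.

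\begin{corollary}
Suppose $r\ge4d+10$. Let $\Gamma$ act real-analytically on a closed manifold $N$ of any dimension, preserving an ergodic smooth volume. Then every measurable equivariant map $N\to M$ takes almost all of its values in one finite orbit.
\end{corollary}

\subsubsection{Bernoulli shifts and actions of $G$}
The next theorem needs no finite-dimensional structure on the source.

\begin{theorem}\label{thm:prod}
Suppose $r\ge4d+10$. Let $Y_0$ be any ergodic probability-preserving $\Gamma$-space. Let $Y_1$ be either a Bernoulli shift of $\Gamma$ or an ergodic probability-preserving $G$-space. Then every measurable $\Gamma$-equivariant map $Y_0\times Y_1\to M$ is independent of the second coordinate. In particular, every measurable equivariant map $Y_1\to M$ is constant.
\end{theorem}

\subsubsection{Finite extensions of projective actions}
Let $Q\subset G$ be parabolic. A \emph{finite extension} of $G/Q$ is the space $G/Q\times\{1,\dots,k\}$, with the Lebesgue measure class, together with a measurable $\Gamma$-action which projects to the standard action on $G/Q$.

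\begin{theorem}\label{thm:proj}
Suppose $r\ge4d+10$. Let $Q$ be a maximal parabolic subgroup or, more generally, a parabolic subgroup whose Levi subgroup has a simple factor of real rank at least $2d+5$. Then every measurable equivariant map from a finite extension of $G/Q$ to $M$ has finite essential image.
\end{theorem}

Thus the projective alternative of \cite[Theorem 1.7]{BRHW} does not occur for actions by homeomorphisms in these dimensions.

From now on we assume $r\ge 4d+10$.

\section{Suspension construction and its properties}\label{sec:susp}

For a $\Gamma$-space $Y$, let $\hat Y$ be the quotient of $G\times Y$ by the relation $(g,y)\sim(g\gamma\inv,\gamma y)$. The group $G$ acts on the first coordinate, and $\hat Y$ fibers equivariantly over $G/\Gamma$. An invariant probability measure on $Y$ induces a $G$-invariant probability measure on $\hat Y$, and one is ergodic exactly when the other is.

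For $Y=M$ we write $M^\alpha$ for this space and $\pi\colon M^\alpha\to G/\Gamma$ for the projection. It is a topological manifold and a locally trivial bundle with fiber $M$. A measurable equivariant map $\phi\colon Y\to M$ induces the $G$-equivariant map
\[
\hat\phi\colon\hat Y\to M^\alpha,\qquad \hat\phi[g,y]=[g,\phi(y)].
\]

\subsection{Test spaces and sections}
Set
\[
t=d+2,\qquad H=\SL(2,\R)^t,\qquad \lambda=\frac1{2t\,4^t}.
\]

\begin{definition}
A \emph{test space} consists of
\begin{enumerate}
\item a connected simple subgroup $G_0\subset G$ of real rank at least $2$, and a homomorphism $H\to G_0$ with finite kernel;
\item an ergodic probability-preserving $G_0$-space $(Z,\zeta)$;
\item a $G_0$-equivariant map $\pi_Z\colon Z\to G/\Gamma$ sending $\zeta$ to the Haar measure.
\end{enumerate}
A \emph{section} is a measurable $H$-equivariant map $x\colon Z\to M^\alpha$ with $\pi\circ x=\pi_Z$. We write $\calS(Z)$ for the set of sections modulo null sets, with the topology of convergence in measure.
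\end{definition}

\subsection{Spectral gap}
Let $F\subset\SL(2,\R)$ be a discrete free subgroup with a finite basis. Let $A$ consist of the basis elements and their inverses, and put $q=\#A$. Write $A_i$ for the copy of $A$ in the $i$th factor of $H$, and $P_i=q\inv\sum_{a\in A_i}a$.

\begin{claim}\label{claim:gap}
Given a test space, if $q$ is large enough then each $P_i$ has norm at most $\lambda$ in every unitary representation of $G_0$ without nonzero invariant vectors. Moreover, $F^t$ acts ergodically and essentially freely on $Z$.
\end{claim}

\begin{proof}
We use the transfer argument of \cite{Nev}. Let $U$ be such a representation, $v$ a unit vector, and $m$ as in \ref{F4}. The restriction of $(U\otimes\bar U)^{\otimes m}$ to the $i$th copy of $F$ is contained in a multiple of the regular representation. Jensen's inequality and Kesten's formula give
\[
\langle U(P_i)v,v\rangle^{2m}\le\frac1q\sum_{a\in A_i}|\langle U(a)v,v\rangle|^{2m}\le\frac{2\sqrt{q-1}}q .
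\]
As $U(P_i)$ is self-adjoint, the norm bound follows, and with it ergodicity. The torsion-free group $F^t$ embeds in $G$ and meets the finite center trivially. A non-central element of $G$ fixes only a null set in $G/\Gamma$, which gives freeness.
\end{proof}

Whenever a test space is given, we fix such an $F$. By ergodicity, two sections are either equal or different almost everywhere.

\section{Cubes, cochains, and expansion}\label{sec:cubes}

Fix a test space $Z$, and discard a null set so that $F^t$ acts freely. All cochains in this paper have coefficients in $\F$.

\subsection{The measurable cube complex}
A \emph{tuple} of type $I\subset\{1,\dots,t\}$ is a family $\ba=(a_i)_{i\in I}$ with $a_i\in A_i$; its length is $\#I$. For $z\in Z$, the set
\[
\sigma(z,\ba)=\Big\{\Big(\prod_{i\in I'}a_i\Big)z: I'\subset I\Big\}
\]
is a \emph{cube} of type $I$ and dimension $\#I$. These cubes make each $F^t$-orbit a product of $t$ regular trees of degree $q$. Each point lies in $(q+1)^t$ cubes.

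Every cube has a unique presentation in which all the $a_i$ are basis elements. This identifies the set of cubes with finitely many copies of $Z$, and so gives it a finite measure. A \emph{$k$-cochain} is a measurable $\F$-valued function on $k$-cubes, modulo null sets. We write $|c|$ for the measure of the support of $c$; this defines a complete metric on $k$-cochains. The coboundary $\delta c$ sums $c$ over the facets of a cube, and $|\delta c|\le tq|c|$. Cochains of negative degree are zero.

\subsection{A local inequality}
Fix $J\subset\{1,\dots,t\}$ and consider tuples whose type lies in $J$. For an $\F$-valued function $g$ on such tuples of length $l$, put $\|g\|=q^{-l}\#\operatorname{supp}g$. Let $\delta g$ be the function on tuples of length $l+1$ obtained by summing $g$ over all deletions of one entry.

\begin{lemma}\label{lem:local}
If $0\le l<\#J$, there is a function $g'$ on tuples of length $l-1$ (zero if $l=0$) with $\|g+\delta g'\|\le4^t\|\delta g\|$.
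\end{lemma}

\begin{proof}
Choose $b_i\in A_i$, $i\in J$, uniformly and independently. Define operators as follows.
\begin{itemize}
\item $\delta_ig(\ba)$ is the value of $g$ at $\ba$ with $a_i$ deleted if $i$ is in the type of $\ba$, and is $0$ otherwise.
\item $h_ig(\ba)$ is the value of $g$ at $\ba$ with $b_i$ inserted if $i$ is not in the type of $\ba$, and is $0$ otherwise.
\end{itemize}
Then $\delta=\sum\delta_i$, and operators with different indices commute. Put $p_i=1+\delta_ih_i+h_i\delta_i$. If $i$ is not in the type of $\ba$, then $p_ig(\ba)=0$. Otherwise $p_ig(\ba)=g(\ba)+g(\ba')$, where $\ba'$ is $\ba$ with $a_i$ replaced by $b_i$. Each $p_i$ commutes with $\delta$. For $h=\sum_{i\in J}\big(\prod_{j\in J,\,j<i}p_j\big)h_i$, telescoping gives
\[
\delta h+h\delta=1+\prod_{i\in J}p_i .
\]
The product vanishes in length $l<\#J$. Hence $g+\delta hg=h\delta g$.

Let $\ba$ be a uniformly random tuple of a given type. Then $h\delta g(\ba)$ is a sum of at most $2^t$ values of $\delta g$, each taken at a tuple which is uniformly distributed in its type. So it is nonzero with probability at most $2^t\|\delta g\|$. Summing over the at most $2^t$ types, the expectation of $\|h\delta g\|$ is at most $4^t\|\delta g\|$. Take $g'=hg$ for a suitable choice of the $b_i$.
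\end{proof}

\subsection{Small cocycles are coboundaries}
\begin{lemma}\label{lem:fill}
There are $\epsilon,D>0$, depending only on $t$ and $q$, with the following property. If $0\le k\le t-1$ and $c$ is a $k$-cocycle with $|c|<\epsilon$, then $c=\delta b$ for some $b$ with $|b|\le D|c|$. For $k=0$ this means that $c=0$.
\end{lemma}

\begin{proof}
Put $n_0=(q+1)^t$ and $D=2n_0$. Apply Ekeland's variational principle \cite{Eke} to the continuous function $b\mapsto|c+\delta b|$ on $(k-1)$-cochains. We obtain $b$ such that $c'=c+\delta b$ satisfies
\begin{equation}\label{eq:ekeland}
|c'|+D\inv|b|\le|c|,\qquad |c'+\delta b'|\ge|c'|-D\inv|b'|\quad\text{for all }b'.
\end{equation}
It suffices to show that $c'=0$.

We first check that $c'$ is \emph{locally minimal}: for almost every $z$, the number of cubes through $z$ in the support of $c'$ cannot be reduced by adding the coboundary of a function supported on cubes through $z$. Otherwise, by freeness, there is a set $W$ of positive measure on which a reduction is possible and no two points of which lie in a common cube. Make a measurable choice of reductions at all points of $W$ at once. This gives $b'$ with $|b'|\le n_0\zeta(W)$ and $|c'+\delta b'|\le|c'|-\zeta(W)$, contrary to \eqref{eq:ekeland}.

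Let $\sigma$ be a cube of type $I$ and dimension $j\le k$. The cubes containing $\sigma$ correspond to the tuples with type in the complement $J$ of $I$. So $c'$ restricts to a function $c'_\sigma$ on tuples of length $k-j<\#J$. Put
\[
f_j(\sigma)=\|c'_\sigma\|=q^{-(k-j)}\,\#\{\varrho\supset\sigma: c'(\varrho)=1\},\qquad f_{-1}=0 .
\]
Local minimality at a vertex of $\sigma$ and Lemma \ref{lem:local} give $f_j(\sigma)\le4^t\|\delta c'_\sigma\|$.

Suppose $\delta c'_\sigma(\tau)=1$ for a $(k+1)$-cube $\tau\supset\sigma$. Since $c'$ is a cocycle, $c'(\varrho)=1$ for some facet $\varrho$ of $\tau$ which does not contain $\sigma$. Either $\varrho$ contains a facet $\sigma'$ of $\sigma$, or it contains a parallel cube $a\sigma$ with $a\in A_i$ and $i\in J$. In both cases $\sigma$ and $\varrho$ determine $\tau$. Counting these possibilities and dividing by $q^{k+1-j}$, we get
\begin{equation}\label{eq:pointwise}
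f_j(\sigma)\le4^t\Big(\sum_{\sigma'\text{ facet of }\sigma}f_{j-1}(\sigma')+\sum_{i\in J}\frac1q\sum_{a\in A_i}f_j(a\sigma)\Big).
\end{equation}

Let $m_j$ be the largest $L^2(\zeta)$-norm of the bounded functions $z\mapsto f_j(\sigma(z,\ba))$, as $\ba$ ranges over tuples of length $j$. Each of these functions has integral at most $2^t|c'|$. For $i\in J$ and $a\in A_i$ we have $a\sigma(z,\ba)=\sigma(az,\ba)$, so the averages in \eqref{eq:pointwise} are given by the operators $P_i$. Claim \ref{claim:gap} yields
\[
m_j\le4^t\big(2t\,m_{j-1}+t\lambda\,m_j+t2^t|c'|\big).
\]
Since $4^tt\lambda=\frac12$ and $m_{-1}=0$, induction gives $m_k\le D_1|c'|$ with $D_1$ depending only on $t$. But $f_k$ is the indicator function of the support of $c'$, so
\[
|c'|\le n_0m_k^2\le n_0D_1^2|c'|^2 .
\]
Hence $c'=0$ provided $|c|<\epsilon:=(n_0D_1^2)\inv$.
\end{proof}

\subsection{Cochains with parameters}
Let $T$ be a finite simplicial complex. An \emph{$n$-cochain over $T$} assigns to each simplex $\Delta$ of $T$ a cochain $f(\Delta)$ of degree $n-\dim\Delta$. It is thus a function on the $n$-cells $\Delta\times\sigma$. Define
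\[
\td f(\Delta)=\delta f(\Delta)+\sum_{\Delta'\text{ facet of }\Delta}f(\Delta'),\qquad |f|_\infty=\max_\Delta|f(\Delta)| .
\]
Then $\td^2=0$, and $\td$ commutes with restriction to subcomplexes. It is essential that the constants in the next lemma do not depend on $T$.

\begin{lemma}\label{lem:param}
There are $\epsilon',D'>0$, depending only on $t$ and $q$, with the following property. Let $f$ be an $n$-cochain over $T$ with $n\le t-1$, $\td f=0$, and $|f|_\infty<\epsilon'$. Then $f=\td g$ for some $g$ with $|g|_\infty\le D'|f|_\infty$.
\end{lemma}

\begin{proof}
We solve the equations
\[
\delta g(\Delta)=f(\Delta)+\sum_{\Delta'\text{ facet of }\Delta}g(\Delta')
\]
by induction on $\dim\Delta\le n$. The right side is a cocycle, because $\td f=0$ and the equations hold for the facets of $\Delta$. As $\Delta$ has at most $t$ facets, the right side has size at most $|f|_\infty+t\max_{\Delta'}|g(\Delta')|$. If this is less than $\epsilon$, Lemma \ref{lem:fill} gives a solution which is larger by a factor of at most $D$. When $\dim\Delta=n$, the same lemma says that the right side vanishes. There are at most $t$ stages, so $\epsilon'$ and $D'$ can be chosen in terms of $t$, $\epsilon$, and $D$.
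\end{proof}

\section{Main propositions and proofs of Theorems \ref{thm:alg}, \ref{thm:prod}, and \ref{thm:proj}}

\subsection{A Borsuk--Ulam theorem for sections}
All three theorems follow from the next proposition, which is proved in Section \ref{sec:BU}. Let $\mathbb B\subset\R^{d+1}$ be the closed unit ball and $S^d$ its boundary.

\begin{proposition}\label{prop:BU}
Let $Z$ be a test space and let $v\mapsto x_v$ be a continuous map $\mathbb B\to\calS(Z)$. Then $x_v=x_{-v}$ for some $v\in S^d$.
\end{proposition}

\subsection{Invariance under symmetries of the fibers}
We first choose $H$ so that it fixes many vectors in every representation. Since $3t+d+1=4d+7\le r$, there is a homomorphism with finite kernel
\[
\SL(3,\R)^t\times\SL(d+1,\R)\to G .
\]
In this subsection, $H$ maps to $G$ through the upper left corners of the factors $\SL(3,\R)$.

\begin{claim}\label{claim:rep}
If $G$ acts nontrivially on a finite-dimensional real vector space $V$, then the space $V^H$ of $H$-fixed vectors has dimension at least $d+1$.
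\end{claim}

\begin{proof}
As $\lieg$ is simple, $\SL(d+1,\R)$ acts nontrivially. So $V\otimes\mathbb C$ has an irreducible summand $V_1\otimes\dots\otimes V_t\otimes W$ for the product above in which $W$ is nontrivial, whence $\dim W\ge d+1$. By the branching rule for $\mathrm{GL}(2)\subset\mathrm{GL}(3)$, the representation with highest weight $(n_1,n_2,n_3)$ contains the one with highest weight $(n_2,n_2)$. Thus each $V_i$ has a nonzero vector fixed by $\SL(2,\R)$.
\end{proof}

\begin{proposition}\label{prop:sym}
Let $Y$ be an ergodic probability-preserving $\Gamma$-space. Let a connected Lie group $L$ act measurably on $Y$, preserving the measure, and let $\rho\colon G\to\Aut(L)$ be a continuous homomorphism with
\begin{equation}\label{eq:normalize}
\gamma(ly)=\rho(\gamma)(l)\,\gamma y\qquad(\gamma\in\Gamma,\ l\in L).
\end{equation}
Given a measurable equivariant map $\phi\colon Y\to M$, consider the closed $\rho(G)$-invariant subgroup
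\[
L_\phi=\{l\in L:\phi\circ\rho(g)(l)=\phi\text{ for every }g\in G\}.
\]
Then $L_\phi$ has codimension at most $d$, and $G$ acts trivially on the quotient $\liel/\liel_\phi$ of the Lie algebras.
\end{proposition}

\begin{proof}
The suspension $Z=\hat Y$ is a test space with $G_0=G$. By \eqref{eq:normalize}, the formula
\begin{equation}\label{eq:fiberaction}
l\,[g,y]=[g,\rho(g)\inv(l)\,y]
\end{equation}
extends the $G$-action to a measure-preserving action of $G\ltimes L$ in which $L$ preserves the fibers over $G/\Gamma$. We have $\hat\phi\circ l=\hat\phi$ exactly when $l\in L_\phi$.

Let $L^H$ be the subgroup fixed by $\rho(H)$. For $l\in L^H$ the map $\hat\phi\circ l$ is a section, and it depends continuously on $l$. If $L^H\cap L_\phi$ had codimension greater than $d$ in $L^H$, a small ball transverse to it would give a continuous injection $\mathbb B\to\calS(Z)$. This contradicts Proposition \ref{prop:BU}. By complete reducibility,
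\[
\dim(\liel/\liel_\phi)^H=\dim\liel^H-\dim\liel_\phi^H\le d .
\]
Claim \ref{claim:rep} shows that $G$ acts trivially on $\liel/\liel_\phi$, and then $\dim\liel/\liel_\phi\le d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prod}]
In both cases $Y_1$ is mixing for $\Gamma$, so $Y=Y_0\times Y_1$ is ergodic. We apply Proposition \ref{prop:sym} with $L=G$ acting on $Y_1$ alone. If $Y_1$ is a $G$-space, we use the given action and let $\rho$ be conjugation. If $Y_1$ is a Bernoulli shift, we may replace it by its extension $(G/\Gamma)^\Gamma$. We then let $L$ act on all coordinates simultaneously and take $\rho$ trivial. This $L$-action is ergodic because $G/\Gamma$ is mixing. In either case \ref{F1} gives $L_\phi=L$. As $L$ is ergodic on $Y_1$, the theorem follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:alg}}
We may pass to finite linear covers of $G$ and to finite-index subgroups of $\Gamma$. The first three steps reduce the theorem to the setting of Proposition \ref{prop:sym}.

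\subsubsection*{Step 1: lifting the action to $L/\Lambda$}
Let $L^\circ$ be the identity component of $L$. Since $Y$ is connected, $L=KL^\circ\Lambda$. We may therefore replace $L$ by $KL^\circ$, adjusting each $b$ by an element of $\Lambda$. We may also divide by the largest normal subgroup of $L$ contained in $K$. Now $K\backslash L$ is connected and $L$ acts faithfully on it from the right. In particular $\mathrm{Ad}$ is injective on $K$.

Let $\tilde\Gamma$ be the group of pairs $(\gamma,f)$, where $f(l\Lambda)=\theta(l)b\Lambda$ is as in the definition of an algebraic action and induces $\gamma$ on $Y$. Suppose $f$ induces the identity. By Baire's theorem and analyticity, we can change $b$ by an element of $\Lambda$ so that $K\theta(l)b=Kl$ for all $l$. Then $b\in K$. The automorphism $\theta'(l)=b\inv\theta(l)b$ satisfies $Kl\theta'(l')=Kll'$ for all $l,l'$, and so is the identity. Thus $f$ is left translation by $b$. This shows that $\tilde\Gamma$ is an extension of $\Gamma$ by $K$.

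The map $(\gamma,f)\mapsto D\theta$ is a linear representation of $\tilde\Gamma$ which is faithful on $K$. In the Zariski closure of its image, $K$ is a compact normal subgroup. By the Levi decomposition, the identity component of this closure has a normal subgroup $B$ which meets $K$ in a finite group and generates that component together with $K^\circ$. The preimage of $B$ in $\tilde\Gamma$ maps with finite kernel onto a finite-index subgroup of $\Gamma$, so it is finitely generated. Selberg's lemma, applied to its linear image, gives a finite-index subgroup which meets $K$ trivially.

Hence a finite-index subgroup of $\Gamma$ lifts to $L/\Lambda$. Treating the finitely many components of $L/\Lambda$ separately, we may assume that $K$ is trivial and that $L$ is connected and simply connected.

\subsubsection*{Step 2: superrigidity}
We have $\gamma(ly)=\theta_\gamma(l)\gamma y$ for a homomorphism $\gamma\mapsto\theta_\gamma$ to $\Aut(L)=\Aut(\liel)$. Write $\theta_\gamma=\rho(\gamma)\kappa(\gamma)$ as in \ref{F2}, and let $K'$ be the closure of $\kappa(\Gamma)$. On $Y\times K'$ define
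\[
\gamma(y,k)=(\gamma y,\kappa(\gamma)k),\qquad l(y,k)=(k(l)y,k),\qquad k'(y,k)=(y,k{k'}\inv).
\]
The last two formulas give a transitive action of $L\rtimes K'$ with discrete stabilizers. It satisfies \eqref{eq:normalize} when $\rho$ is extended to act trivially on $K'$. Replacing $Y$ by $Y\times K'$, we may assume \eqref{eq:normalize}.

\subsubsection*{Step 3: ergodicity}
By \eqref{eq:fiberaction}, $\hat Y$ is the quotient of $G\ltimes L$ by a lattice. By \ref{F5}, each $G$-ergodic component is the invariant measure on a closed orbit of $G\ltimes L'$, for some connected $\rho(G)$-invariant subgroup $L'\subset L$. The stabilizer of a point $[e,y]$ of this orbit is a lattice in $G\ltimes L'$, and its projection $\Gamma'$ to $G$ lies in $\Gamma$. Hence $\Gamma'$ has finite index in $\Gamma$, the orbit $L'y$ is $\Gamma'$-invariant and of finite volume, and the component is the suspension of the $\Gamma'$-action on $L'y$. It is therefore enough to show that $\phi$ is constant when $\Gamma$ is ergodic on $Y=L/\Lambda$ and \eqref{eq:normalize} holds.

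\subsubsection*{Step 4: the ergodic case}
Write $\liel=\liel^G\oplus\liel'$, where $\liel'$ is the sum of the nontrivial irreducible $G$-submodules. Since $\liel^G$ normalizes $\liel'$, the subalgebra generated by $\liel'$ is an ideal. By Proposition \ref{prop:sym} it lies in $\liel_\phi$. Let $N$ be the largest normal subgroup of $L$ contained in $L_\phi$. Then $N$ is $\rho(G)$-invariant and $G$ acts trivially on $L/N$.

Let $R$ be the closure of $N\Lambda$. As a function on $L$, the map $\phi$ is right-invariant under $N$ and $\Lambda$, and hence under $R$. So it factors through $L/R$. The action of $\Gamma$ descends to $L/R$, where it commutes with $L$. It is thus given by right translations by elements of the normalizer of $R$. Ergodicity provides a dense orbit, so this normalizer is all of $L$. The group $L/R$ has finite Haar measure. It is therefore compact and connected, and $\Gamma$ maps to it with dense image.

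The group $R$ is $\rho(G)$-invariant and acts trivially on $L/R$, so $R\subset L_\phi$. Hence $L/R$ acts transitively on $L/L_\phi$, which has dimension at most $d$. A torus acting faithfully on this connected manifold has dimension at most $d<r$. By \ref{F3}, the action of $L/R$ is trivial. Thus $L_\phi=L$ and $\phi$ is constant. \qed

\subsection{Invariance of measures with finite fibers}
\begin{proposition}\label{prop:finite}
Let $G_0\subset G$ be the image of a nontrivial homomorphism from $\SL(2d+4,\R)$. Let $C\subset G$ be a connected simple subgroup which commutes with $G_0$ and whose Lie algebra contains $\mathfrak{sl}(d+2,\R)$. Let $\mu$ be a $G_0$-invariant probability measure on $M^\alpha$ which projects to the Haar measure and has finitely supported conditional measures on fibers. Then $\mu$ is $C$-invariant.
\end{proposition}

\begin{proof}
As $G_0$ is ergodic on $G/\Gamma$, the measure $\mu$ has finitely many ergodic components, and each satisfies the same hypotheses. So we may assume that $\mu$ is ergodic. Its conditional measure over $\omega\in G/\Gamma$ is then uniform on $k$ points $f_1(\omega),\dots,f_k(\omega)$, which we label measurably. Define a permutation $\beta(a,\omega)$, for $a\in G_0$, by $af_j(\omega)=f_{\beta(a,\omega)j}(a\omega)$.

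For $c\in C$ put $Z_c=(M^\alpha,c_*\mu)$. With $H$ block diagonal in $\SL(2d+4,\R)$, each $Z_c$ is a test space. Label its fibers by $f^c_j(\omega)=cf_j(c\inv\omega)$. These maps depend continuously in measure on $c$, and $a$ permutes the labels by $\beta(a,c\inv\omega)$.

We identify nearby spaces $Z_c$ by the usual local rigidity argument for cocycles of Kazhdan groups (compare \cite{Fur}). In the relatively independent joining of $Z_c$ and $Z_{c'}$ over $G/\Gamma$, let $E$ be the set of pairs with equal labels. For fixed $a$, the measure of $\{\omega:\beta(a,c\inv\omega)\ne\beta(a,{c'}\inv\omega)\}$ tends to zero as $c\inv c'\to e$. Hence $\|P_1\mathbf 1_E-\mathbf 1_E\|_2\to0$. By Claim \ref{claim:gap}, $\mathbf 1_E$ is close to a $G_0$-invariant function, and so $E$ is close in measure to a $G_0$-invariant set $E'$.

The number of $E'$-partners of a point of $Z_c$ is constant by ergodicity. It equals $1$ when $c\inv c'$ is near $e$. Then $E'$ is the graph of an equivariant map $J_{c',c}\colon Z_c\to Z_{c'}$ over $G/\Gamma$. This map preserves labels outside a set whose measure tends to zero as $c\inv c'\to e$. It sends $c_*\mu$ to an invariant measure which is absolutely continuous with respect to $c'_*\mu$, and so equal to it.

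For $c$ and $c'$ near $e$, the equivariant maps $J_{c',c}\circ J_{c,e}$ and $J_{c',e}$ agree on a set of positive measure, and hence almost everywhere. It follows that $c\mapsto J_{c,e}$ is a continuous map from a neighborhood of $e$ to $\calS(Z_e)$. If $J_{c,e}=J_{c',e}$, then $c_*\mu=c'_*\mu$. Proposition \ref{prop:BU} now shows that the stabilizer of $\mu$ in $C$ has codimension at most $d$. By \ref{F1} it equals $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:proj}]
We may take $Q$ standard. If $Q$ is maximal, then $r\ge4d+10$ implies that its Levi subgroup has a simple factor of real rank at least $2d+5$. So in all cases the simple roots of the Levi subgroup include an interval $[a,a+2d+3]\subset[1,r-1]$.

Let $\phi\colon G/Q\times\{1,\dots,k\}\to M$ be equivariant, and put $\nu_\xi=k\inv\sum_j\delta_{\phi(\xi,j)}$. Then $\nu_{\gamma\xi}=\alpha(\gamma)_*\nu_\xi$. Let $\mu$ be the measure on $M^\alpha$ which projects to the Haar measure and has conditional measure $[g,\cdot\,]_*\nu_{g\inv Q}$ over $g\Gamma$. It is $Q$-invariant, so its stabilizer is a standard parabolic subgroup. Let $\Pi'\supset[a,a+2d+3]$ be the set of simple roots of the Levi subgroup of this stabilizer.

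Proposition \ref{prop:finite}, applied with $G_0\subset G_I$ and $C=G_J$, gives the following rule. Let $I\subset\Pi'\cap[1,r-1]$ be an interval with $2d+3$ elements. Let $J$ be a connected set of at least $d+2$ simple roots which is disjoint from $I$ and not adjacent to it. Then $J\subset\Pi'$. We apply the rule twice.
\begin{itemize}
\item Suppose $a\ge d+3$. Taking $I=[a+1,a+2d+3]$ and $J=[1,a-1]$ gives $[1,2d+4]\subset\Pi'$. Then take $I=[1,2d+3]$ and $J=[2d+5,r]$.
\item Suppose $a\le d+2$. Taking $I=[a,a+2d+2]$ and $J=[a+2d+4,r]$ gives $[a,r]\subset\Pi'$. Then take $I=[d+4,3d+6]$ and $J=[1,d+2]$.
\end{itemize}
In both cases $\Pi'=[1,r]$, so $\mu$ is $G$-invariant. This means that $\nu_\xi$ is almost everywhere equal to one measure, and $\phi$ takes its values in the finite support of that measure.
\end{proof}

\section{Proof of Proposition \ref{prop:BU}}\label{sec:BU}

Suppose that $x_v\ne x_{-v}$ for all $v\in S^d$. Then for each such $v$ we have $x_v(z)\ne x_{-v}(z)$ for almost every $z$. With $\epsilon'$ and $D'$ as in Lemma \ref{lem:param}, fix $\eta>0$ such that
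\[
(1+D')\eta<\epsilon' .
\]
We will count coincidences between antipodal sections modulo $2$. The count defines a cochain over $\RP^d\times[0,1]$ which is a cocycle up to an error of size $\eta$, and Lemma \ref{lem:param} will remove the error.

\subsection{The class of the diagonal}
Using a proper embedding of the manifold $M^\alpha$ in some $\R^N$, regard $M^\alpha$ as a closed subset of $G/\Gamma\times\R^N$, with $\pi$ the first projection. Let $\calW'$ be the smooth manifold obtained from $S^d\times G/\Gamma\times\R^N\times\R^N$ by the identification
\[
(v,\omega,p,p')\sim(-v,\omega,p',p).
\]
We write its points as $[v,P,P']$, where $P=(\omega,p)$ and $P'=(\omega,p')$. Let $\calW$ be the closed subset on which $P,P'\in M^\alpha$, and let $\calD\subset\calW$ be the subset on which $P=P'$. Then $\calW$ is a topological manifold, so there are an open neighborhood $\calO\subset\calW'$ of $\calW$ and a retraction $\ret\colon\calO\to\calW$.

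The set $\calD$ is a closed, locally flat submanifold of $\calW$ of codimension $d$. Let
\[
\vartheta\in H^d(\calW,\calW\sm\calD;\F)
\]
be its Thom class.

\begin{claim}\label{claim:euler}
For each $P\in M^\alpha$, the class $\vartheta$ takes the value $1$ on the cycle $\RP^d\to\calW$ given by $[v]\mapsto[v,P,P]$.
\end{claim}

\begin{proof}
Choose a neighborhood of $P$ of the form $U_0\times\R^d$, with $U_0$ open in $G/\Gamma$. Take the sum and difference of the two fiber coordinates. The corresponding open subset of $\calW$ becomes the product of $U_0\times\R^d$ with the sum of $d$ copies of the tautological line bundle over $\RP^d$, and $\calD$ becomes the zero section. The Thom class restricts to the top Stiefel--Whitney class $w_1^d$, which is nonzero.
\end{proof}

We will need to evaluate $\vartheta$ measurably.

\begin{claim}\label{claim:borel}
Let $\calK$ be a subcomplex of a triangulation of $\calO$. Every class in $H^d(\calO,\calK;\F)$ is represented by a singular cocycle which vanishes on simplices in $\calK$ and is a Borel function of the singular simplex.
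\end{claim}

\begin{proof}
Enumerate the vertices, and send each point of $\calO$ to the first vertex at which its barycentric coordinate is largest. Cover $\calO$ by open sets on which every barycentric coordinate varies by less than $1/(\dim\calO+1)$. If a singular simplex lies in one of these sets, its vertices are sent to vertices of a common simplex. This defines a chain map from small singular chains to simplicial chains. It respects $\calK$, and by the straight-line homotopy it induces the usual isomorphism on homology.

Precompose this map with the chain equivalence from all singular chains to small ones in \cite[Proposition 2.21]{Hat}. That equivalence is given by a fixed formula once we know how many barycentric subdivisions make the simplex and each of its facets small. These numbers are Borel functions of the simplex. So the pullback of a simplicial cocycle vanishing on $\calK$ has the required properties.
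\end{proof}

\subsection{Extending sections over cubes}
For each basis element $a$ of $F$, choose a path $a(s)$, $0\le s\le1$, from $e$ to $a$ in $\SL(2,\R)$. Present a cube $\sigma=\sigma(z,\ba)$ of type $I$ using basis elements, and identify it with $[0,1]^I$. For a section $x$ define a continuous map
\[
x^\sigma\colon\sigma\to M^\alpha,\qquad x^\sigma(s)=\Big(\prod_{i\in I}a_i(s_i)\Big)x(z).
\]
These maps are compatible with passing to faces, because $x$ is equivariant and the factors of $H$ commute. The projection $\pi\circ x^\sigma$ does not depend on $x$. If sections $x_n$ converge to $x$ almost everywhere, then $x_n^\sigma\to x^\sigma$ uniformly for almost every $\sigma$.

For $v\in S^d$ and almost every $\sigma$, the image of
\[
s\mapsto[v,x_v^\sigma(s),x_{-v}^\sigma(s)]
\]
is a compact subset of $\calW\sm\calD$. So there is a relatively compact open subset $U$ of $\calW\sm\calD$ which contains this image for all $\sigma$ outside a set of measure less than $\eta$. For fixed $U$ this condition is open in $v$. By compactness of $S^d$, one set $U$ works for all $v$.

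Triangulate $\calO$ finely enough that some finite subcomplex $\calK$ contains $\overline U$ in its interior and satisfies $\ret(\calK)\cap\calD=\emptyset$. Let $\vartheta_0$ be a cocycle representing $\ret^*\vartheta\in H^d(\calO,\calK;\F)$, chosen as in Claim \ref{claim:borel}.

\subsection{Interpolating in the parameter}
Triangulate $T=\RP^d\times[0,1]$, with the boundary components $T_0=\RP^d\times\{0\}$ and $T_1=\RP^d\times\{1\}$ as subcomplexes. Lift the triangulation to $S^d\times[0,1]$. For $y=(v,u)$ in this cover, write $x_y=x_{uv}$ and $-y=(-v,u)$. If $y$ has barycentric coordinates $(y_w)$ with respect to the vertices $w$, put
\[
X^\sigma(y,s)=\sum_wy_w\,x_w^\sigma(s).
\]
The convex combination is taken in a single fiber of $G/\Gamma\times\R^N$. We obtain continuous maps
\[
\Psi^\sigma\colon T\times\sigma\to\calW',\qquad \Psi^\sigma([y],s)=[v,X^\sigma(y,s),X^\sigma(-y,s)],
\]
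which are compatible with passing to faces of $\sigma$. Call a cell $\Delta\times\sigma$ \emph{admissible} if $\Psi^\sigma$ maps it into $\calO$. Faces of admissible cells are admissible. All cells over $T_0$ are admissible, since there $X^\sigma(y,s)=x_0^\sigma(s)$.

\begin{claim}\label{claim:fine}
If the triangulation of $T$ is fine enough, then for every simplex $\Delta$:
\begin{enumerate}
\item the cubes $\sigma$ for which $\Delta\times\sigma$ is not admissible have measure less than $\eta$;
\item if $\Delta\subset T_1$, the cubes $\sigma$ for which $\Psi^\sigma(\Delta\times\sigma)\not\subset\calK$ have measure less than $\eta$.
\end{enumerate}
\end{claim}

\begin{proof}
Otherwise there are triangulations with mesh tending to zero, and simplices $\Delta_n$ in them, for which one of the two assertions fails. Pass to a subsequence so that lifts of $\Delta_n$ converge to a point $y=(v,u)$. The sections attached to their vertices converge in measure to $x_y$, and those attached to the antipodal vertices converge to $x_{-y}$. Along a further subsequence the convergence holds almost everywhere.

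For almost every $\sigma$, the set $\Psi^\sigma(\Delta_n\times\sigma)$ then lies eventually in any given neighborhood of the compact set
\[
\{[v,x_y^\sigma(s),x_{-y}^\sigma(s)]:s\in\sigma\}\subset\calW .
\]
So the measure in (1) tends to zero. If $u=1$, this compact set lies in $U$ for all $\sigma$ outside a set of measure less than $\eta$. So the upper limit of the measures in (2) is less than $\eta$. Either way we have a contradiction.
\end{proof}

Fix such a triangulation. Represent each cell $\Delta\times\sigma$ by the sum of the top-dimensional simplices of its barycentric subdivision, with vertices ordered by dimension. Modulo $2$, the boundary of this singular chain is the sum of the chains of the facets. Define a $d$-cochain $f$ over $T$ by
\[
f(\Delta)(\sigma)=
\begin{cases}
\vartheta_0\big(\Psi^\sigma_*(\Delta\times\sigma)\big)&\text{if $\Delta\times\sigma$ is admissible,}\\
0&\text{otherwise.}
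\end{cases}
\]
It is measurable because $\vartheta_0$ is Borel. Since $\vartheta_0$ is a cocycle, $\td f$ vanishes on admissible cells. Also $f$ vanishes on cells which are mapped into $\calK$. Hence
\begin{equation}\label{eq:three}
|\td f|_\infty<\eta,\qquad(\td f)|_{T_0}=0,\qquad\big|\,f|_{T_1}\big|_\infty<\eta .
\end{equation}

\subsection{The parity contradiction}
For a $d$-cochain $h$ over $T$ and $i\in\{0,1\}$, define a function $Z\to\F$ by
\[
I_i(h)=\sum_{\Delta\subset T_i,\ \dim\Delta=d}h(\Delta).
\]
It has the following two properties.
\begin{enumerate}[label=(\alph*)]
\item If $\td h=0$, then $I_0(h)=I_1(h)$. Indeed, sum the equation $\td h(\Delta)=0$ over all $(d+1)$-simplices of $T$.
\item If $h|_{T_i}$ is a cocycle of size less than $\epsilon'$, then $I_i(h)=0$. Indeed, $h|_{T_i}$ is a coboundary by Lemma \ref{lem:param}, and each $(d-1)$-simplex of $T_i$ is a facet of exactly two $d$-simplices of $T_i$.
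\end{enumerate}

The cocycle $\td f$ has degree $d+1=t-1$. By \eqref{eq:three} and Lemma \ref{lem:param}, there is a $d$-cochain $g$ over $T$ with $\td g=\td f$ and $|g|_\infty\le D'\eta$. Then $f+g$ is a cocycle, and its restriction to $T_1$ has size less than $(1+D')\eta<\epsilon'$. By (a) and (b),
\[
I_0(f+g)=I_1(f+g)=0 .
\]
The restriction $g|_{T_0}$ is a cocycle by \eqref{eq:three}, so (b) also gives $I_0(g)=0$. Hence $I_0(f)=0$ almost everywhere.

On the other hand, $I_0(f)(z)$ is the value of $\vartheta$ on the cycle $[v]\mapsto[v,x_0(z),x_0(z)]$. By Claim \ref{claim:euler} it equals $1$. This contradiction proves Proposition \ref{prop:BU}. \qed

\end{document}
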